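\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xcolor,mdframed}
\usepackage[colorlinks,linkcolor=blue!50!black,citecolor=green!40!black]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{mdresult}{Result}
\newenvironment{result}{\begin{mdframed}[backgroundcolor=gray!15,hidealllines=true]\begin{mdresult}}{\end{mdresult}\end{mdframed}}
\theoremstyle{definition}
\newtheorem{mdalgorithm}{Algorithm}
\newenvironment{Algorithm}{\begin{mdframed}\begin{mdalgorithm}}{\end{mdalgorithm}\end{mdframed}}

\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
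\newcommand{\Freeze}{\textnormal{\textsc{Freeze}}}

\title{Deterministic Worst-Case Dynamic Algorithms\\ for the Lov\'asz Local Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \textbf{Lov\'asz Local Lemma} guarantees an assignment that avoids a collection of unlikely and mostly independent bad events. Recent work uses entropy compression to maintain such an assignment while an adaptive adversary inserts and deletes events. The resulting algorithms are randomized and their update times are amortized.

\medskip

We remove both the randomness and the amortization. Suppose each event depends on at most $k$ of $n$ bits, intersects at most $d$ events, and has probability at most $d^{-50}$. We maintain a solution \textbf{deterministically} in $2^{\poly(k,\log\log n)}$ \textbf{worst-case} time per update. As a consequence, every locally checkable problem on bounded-degree graphs with a randomized distributed algorithm of $o(\log n)$ rounds has a deterministic dynamic algorithm with worst-case update time $2^{\poly(\log\log n)}$. One such problem is $O(\Delta/\ln\Delta)$ coloring of triangle-free graphs.

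\medskip

In place of entropy compression, we resample around each update at rates that decay slowly with distance. The analysis uses an explicit potential function, which allows us to derandomize it.
\end{abstract}

\tableofcontents
\clearpage

\section{Introduction}

The Lov\'asz Local Lemma (LLL)~\cite{EL75} concerns bad events defined over independent variables. Suppose each event has probability at most $p$ and shares variables with at most $d$ events, counting itself. If $epd\le 1$, then some assignment avoids all of the events. The lemma underlies many results in graph coloring, including Johansson's theorem that triangle-free graphs of maximum degree $\Delta$ are $O(\Delta/\ln\Delta)$ colorable~\cite{Joh96}. An assignment can be found by the resampling algorithm of Moser and Tardos~\cite{Mos09,MT10}, and also in deterministic polynomial time when the criterion holds with enough slack~\cite{CGH13}.

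This paper is about the dynamic problem, in which events are inserted and deleted and a solution is required after each update. Assadi and Yazdanyar~\cite{AY26} showed that entropy compression extends to this setting, and used it to color dynamic triangle-free graphs against an adaptive adversary. Independently, Haeupler, Mitrovi\'c, Ramachandran, Sheu, and Tarjan~\cite{HMRST26} proved a general dynamic LLL with amortized update time $\widetilde O(\poly(k,d))$, where $k$ is the number of variables per event. Ghaffari and Peng~\cite{GP26} then bounded the expected cost of every individual update, under a polynomial criterion $p\le d^{-O(1)}$ and against an oblivious adversary.

Entropy compression shows that a long execution would compress the random bits it consumes. It therefore needs incompressible bits, and it bounds only the total work. It does not prevent an adversary from preparing an expensive update through many cheap ones. Static algorithms offer no direct remedy. Rerunning the algorithm of~\cite{CGH13} takes polynomial time per update. So does the standard simulation of a deterministic distributed algorithm around the update, since such algorithms need radius $\Omega(\log n)$ even for constant $d$~\cite{CKP19}. We ask whether the dynamic LLL needs randomness or amortization at all.

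\subsection{Our Contributions}

We show that under a polynomial criterion it needs neither.

\begin{result}\label{res:main}
Consider a dynamic LLL instance on $n$ uniform bits in which every event depends on at most $k$ bits and $p\le d^{-50}$. A solution can be maintained deterministically with worst-case update time $2^{\poly(k,\log\log n)}$.
\end{result}

The solution is stored explicitly, so the same bound holds for the number of bits changed per update. We know of no earlier algorithm for the dynamic LLL with subpolynomial update time that is deterministic, or that has a worst-case guarantee against an adaptive adversary, even for constant $k$ and $d$.

For a CNF formula whose clauses have at least $50\log d$ literals, we may discard all but $\lceil 50\log d\rceil$ literals of each clause. The update time is then quasi-polynomial in $d\log n$. For bounded-degree graphs, the completeness of the LLL due to Chang and Pettie~\cite{CP19} turns Result~\ref{res:main} into a general derandomization theorem.

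\begin{result}\label{res:lcl}
On bounded-degree graphs, every locally checkable labeling problem with an $o(\log n)$-round randomized distributed algorithm has a deterministic fully dynamic algorithm with worst-case update time $2^{\poly(\log\log n)}$.
\end{result}

This includes $O(\Delta/\ln\Delta)$ coloring of triangle-free graphs for every constant $\Delta$.

The main ingredient is a dynamic form of the disjointness lemma of Erd\H{o}s and Tetali~\cite{ET90}. By that lemma, if the probabilities of a family of conjunctions sum to at most one, then a random assignment is unlikely to satisfy many of them on disjoint variables. We maintain this property for families that an adversary chooses after seeing the assignment.

\begin{result}\label{res:tool}
Suppose such families are inserted and deleted. Each has at most $M$ conjunctions of at most $m$ literals, and each bit occurs in at most $M$ families, where $M\ge m+\log n$. One can deterministically maintain an assignment that satisfies at most $\poly(m,\log(nM))$ disjoint conjunctions in every family, with worst-case update time $M^{O(m\log(m\log n))}$.
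\end{result}

\paragraph{Our techniques.}
A natural approach to Result~\ref{res:tool} is the logarithmic method~\cite{BS80,OvL81}: for each $j$, resample the bits touched by the last $2^j$ updates. The current assignment is then the outcome of $O(\log n)$ resampling steps. This is also the temporal aggregation principle of Haeupler and Paramonov~\cite{HP26}, which builds on proactive resampling~\cite{BBG22,BSS22}. For our purpose it is too weak. The adversary gets logarithmically many attempts at each bit, and can stop touching a bit once it has the desired value.

We also resample the bits \emph{near} an update, at rates that decay geometrically with distance. All bits of a conjunction then have almost the same rate, so the adversary cannot retry its false literals without risking its true ones. Since there are only $O(\log n)$ steps, the rates can be cut off once they are inverse polylogarithmic. An explicit potential function captures this argument, and we derandomize it by combining conditional expectations with the deletion method~\cite{JR04}. To obtain worst-case bounds, each resampling step is planned in advance, applied gradually, and later undone gradually.

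To prove Result~\ref{res:main}, we start from the shattering method~\cite{Bec91,Alo91,FG17}. Random shattering leaves components of logarithmic size, but the certificates of its failure are too numerous for us to track. We track much smaller certificates and settle for a weaker conclusion: the remaining instance has \emph{slow growth}. For constant $k$, its balls of radius $\poly(\log\log n)$ contain only polylogarithmically many events. A deterministic distributed algorithm then behaves as if the entire instance had polylogarithmic size, and becomes local enough to rerun after every change. This step combines the network decomposition of~\cite{RG20} with ideas from~\cite{GHK18,CKP19}. Our shattering procedure covers dangerous events by centers, as is also done in~\cite{FGHMN26}, and trims certificates in the manner of~\cite{MT10}.

\paragraph{Limitations.}
Our update time is quasi-polylogarithmic, with a large exponent that we have not optimized. We do not know whether it can be made polylogarithmic. The randomized amortized algorithm of~\cite{HMRST26} is faster and allows a nearly sharp criterion. Our coloring application is for constant $\Delta$, so it does not improve the bounds of~\cite{AY26} for large degrees.

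\section{Preliminaries}

\paragraph{Notation.}
We write $[a]=\{1,\dots,a\}$ and $a^+=\max\{a,0\}$. Logarithms are in base two unless written $\ln$, and $n\ge 4$ throughout. A set of vertices is \textbf{$r$-linked} if it becomes connected when we join its vertices at distance at most $r$.

\paragraph{LLL instances.}
An \textbf{event} is given by a nonempty set of Boolean variables and a truth table. Probabilities refer to the uniform distribution. The \textbf{dependency graph} joins events that share a variable. For integers $k,d\ge 2$, a \textbf{$(k,d,p)$-instance} is a collection of events in which each event has at most $k$ variables, at most $d-1$ neighbors, and probability at most $p$. A ball of radius $r$ in its dependency graph has at most $d^r$ events. A \textbf{solution} is an assignment under which no event occurs.

\begin{proposition}[\cite{CGH13}]\label{prop:static}
If $ed\sqrt p\le 1$, then a $(k,d,p)$-instance with $a$ events can be solved deterministically in time $(2^ka)^{O(1)}$.
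\end{proposition}

\begin{proposition}[cf.~\cite{BCKL13}]\label{prop:count}
In a graph of maximum degree at most $D\ge 1$, each vertex lies in at most $(eD)^i$ connected vertex sets of size $i$.
\end{proposition}

\paragraph{Dynamic instances.}
The set of $n$ variables is fixed. The instance is initially empty, and each update inserts or deletes one event. The parameters are known in advance and hold at all times. Dynamic graphs likewise start with no edges. Our algorithms are deterministic, so their guarantees hold for every update sequence.

\paragraph{Distributed algorithms.}
In a $t$-round algorithm in the LOCAL model, the output of a vertex is a function of its ball of radius $t$. We use the following two deterministic algorithms.

\begin{proposition}[\cite{Lin92}]\label{prop:linial}
A graph with maximum degree at most $V$ and distinct identifiers in $[S]$ can be properly colored with $O(V^2)$ colors in $O(\log^*S)$ rounds, with $\poly(V,\log S)$ computation per vertex.
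\end{proposition}

\begin{proposition}[\cite{RG20}]\label{prop:nd}
The vertices of a graph with distinct identifiers in $[S]$ can be given $O(\log S)$ colors so that any two vertices of the same monochromatic component are at distance $O(\log^3S)$ in the graph. This takes $O(\log^7S)$ rounds and $\poly(S)$ computation per vertex.
\end{proposition}

\section{A Deterministic Dynamic Disjointness Lemma}\label{sec:tool}

A \textbf{pattern} $f$ is a conjunction of $|f|\ge 1$ literals on distinct bits. Two patterns are \textbf{disjoint} if they share no bit. A \textbf{constraint} is a set $\cC$ of patterns with
\begin{equation}\label{eq:weight}
\sum_{f\in\cC}2^{-|f|}\le 1.
\end{equation}

\begin{theorem}[Formalizing Result~\ref{res:tool}]\label{thm:tool}
Let $M\ge m+\log n$. Constraints on $n$ bits are inserted and deleted, so that at all times each constraint has at most $M$ patterns, each pattern has at most $m$ literals, and each bit occurs in at most $M$ constraints. There is a deterministic algorithm that maintains $x\in\{0,1\}^n$ such that, in every constraint, $x$ satisfies at most
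\[
K=O\bigl(m^3\log^3(nM)\bigr)
\]
pairwise disjoint patterns. Its worst-case update time is $M^{O(m\log(m\log n))}$.
\end{theorem}

We begin with the effect of a single random resampling step. We then derandomize this step, and finally schedule such steps over time.

\subsection{Setup}

Define
\[
L=\lceil\log n\rceil,\qquad \Lambda=3(L+1),\qquad \xi=\frac{1}{4m\Lambda},\qquad N=\frac m\xi .
\]
A \textbf{count vector} $c$ gives each bit $y$ a number $c_y\in\{0,\dots,N\}$. To \textbf{resample $x$ according to $c$}, independently replace each $x_y$ by a uniform bit with probability $1-(1-\xi)^{c_y}$. We call $c$ \textbf{balanced} for a constraint $\cC$ if
\begin{equation}\label{eq:balanced}
c_y\le(1+1/m)\,c_{y'}+4\qquad\text{whenever $y$ and $y'$ lie in a common pattern of $\cC$.}
\end{equation}
We call it \textbf{full} for $\cC$ if $c_y=N$ for every bit $y$ of $\cC$.

For a pattern $f$ with $r$ literals, let $h=\lfloor(r-1)/2\rfloor$ and
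\[
g_i=\frac{(1+1/m)^i}{\binom{r-1}{i}}\quad\text{for }0\le i\le h,\qquad g_i=0\quad\text{otherwise.}
\]
If exactly $j$ literals of $f$ are false under $x$, define the \textbf{potential} $\psi_f(x)=\sum_{i\ge j}g_i$. It is nonnegative, and it is at least $g_0=1$ when $x$ satisfies $f$.

\begin{lemma}\label{lem:drift}
Let $f\in\cC$, and let $x'$ be obtained by resampling any $x$ according to $c$.
\begin{enumerate}
\item If $c$ is balanced for $\cC$, then $\E[\psi_f(x')]\le e^{1/\Lambda}\bigl(\psi_f(x)+6m^32^{-|f|}\bigr)$.
\item If $c$ is full for $\cC$, then $\E[\psi_f(x')]\le 6m^32^{-|f|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $r=|f|$. In both parts we use that $(1+1/m)^i\le 2$ for $i\le h$.

\textbf{Part 1.} Let $\kappa=-\ln(1-\xi)\le 2\xi$ and $w_y=\kappa c_y\le 2m$. The assignment $x'$ is the state at time $1$ of the continuous-time Markov chain that starts at $x$ and redraws each bit $y$ at rate $w_y$. Equivalently, it flips $y$ at rate $w_y/2$. Let $w$ be the least rate of a bit of $f$. By~\eqref{eq:balanced}, every bit $y$ of $f$ has
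\[
w\le w_y\le(1+1/m)w+8\xi .
\]
In a state with $j$ false literals, the drift of $\psi_f$ is
\[
D=\frac12\Bigl(g_{j-1}\sum_{y\text{ false}}w_y-g_j\sum_{y\text{ true}}w_y\Bigr).
\]
If $j=0$ or $j>h+1$, then $D\le 0$. If $1\le j\le h$, then $(r-j)g_j=(1+1/m)\,jg_{j-1}$. The terms involving $w$ therefore cancel, and
\[
D\le 4\xi\,jg_{j-1}\le 4\xi m\,g_j\le\psi_f/\Lambda .
\]
Finally, $\binom{r-1}{h}\ge 2^{r-1}/r$ gives $g_h\le 4m2^{-r}$. So for $j=h+1$ we have $D\le m^2g_h\le 4m^32^{-r}$. In every state, then, $D\le\psi_f/\Lambda+6m^32^{-r}$. Taking expectations and integrating this differential inequality over unit time proves the claim.

\textbf{Part 2.} Under the uniform distribution, for $i\le h$, the probability of having at most $i$ false literals is at most
\[
(i+1)\binom ri2^{-r}\le 2(i+1)\binom{r-1}{i}2^{-r}.
\]
Hence the uniform mean of $\psi_f$ is at most $\sum_{i\le h}4(i+1)2^{-r}\le 4m^22^{-r}$. When $c$ is full, each bit escapes resampling with probability $(1-\xi)^N\le e^{-m}$. Each assignment to the bits of $f$ thus has probability at most $(1+e^{-m})^m2^{-r}\le\frac32\cdot 2^{-r}$, and the claim follows.
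\end{proof}

The sum of the potentials in a constraint need not be concentrated, because one bit can occur in many patterns. We therefore allow bits to be deleted at unit cost. For a vector $\pi\ge 0$ on the bits of $\cC$, write $\pi(f)=\sum_{y\in f}\pi_y$. Define the \textbf{score}
\[
\Phi(\cC,x)=\min_{\pi\ge 0}\Bigl(\sum_y\pi_y+\sum_{f\in\cC}\bigl(1-\pi(f)\bigr)^+\psi_f(x)\Bigr).
\]
A minimizer can be found by linear programming in time $M^{O(1)}$.

\begin{observation}\label{obs:score}
The assignment $x$ satisfies at most $\Phi(\cC,x)$ pairwise disjoint patterns of $\cC$.
\end{observation}

\begin{proof}
For any $\pi$, a satisfied pattern $f$ and its bits contribute at least $\pi(f)+(1-\pi(f))^+\ge 1$. The contributions of disjoint patterns add up.
\end{proof}

\subsection{Derandomizing One Resampling Step}

A \textbf{plan} on a set $U$ of bits gives each $y\in U$ a trigger $i_y\in[N]\cup\{\infty\}$ and a value $b_y\in\{0,1\}$. Let $c$ be a count vector that vanishes outside $U$. \textbf{Applying the plan to $x$ with counts $c$} replaces $x_y$ by $b_y$ for every $y\in U$ with $i_y\le c_y$.

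We need a single plan that works for many choices of $x$ and $c$. A \textbf{test} is a triple $(\cC,x,c)$, with $x$ and $c$ specified on the bits of $\cC$, such that $c$ is balanced for $\cC$ and vanishes outside $U$. Let
\[
Q=6n^2M\qquad\text{and}\qquad\sigma=12m^3+m\Lambda\ln(2Q).
\]

\begin{lemma}\label{lem:plan}
Given $U$ and $q\le Q$ tests, one can deterministically compute a plan with the following property in time $(|U|+q)M^{O(1)}$. For every test $(\cC,x,c)$, applying the plan to $x$ with counts $c$ gives an assignment $x'$ with
\[
\Phi(\cC,x')\le
\begin{cases}
\sigma & \text{if $c$ is full for $\cC$,}\\
e^{2/\Lambda}\,\Phi(\cC,x)+\sigma & \text{otherwise.}
\end{cases}
\]
\end{lemma}

\begin{proof}
Consider a random plan with independent entries, in which $b_y$ is uniform and $\Pr(i_y>i)=(1-\xi)^i$ for $0\le i\le N$. Applying it with counts $c$ is exactly resampling according to $c$. We fix the pairs $(i_y,b_y)$ one at a time.

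Consider one test. Let $\pi=0$ if $c$ is full, and otherwise let $\pi$ attain $\Phi(\cC,x)$. Put $a_f=(1-\pi(f))^+\le 1$ and $\eta=1/(m\Lambda)$. The test keeps its own set $X$ of deleted bits, initially empty, and the quantity
\[
Z=|X|+\sum_{f\in\cC:\ f\cap X=\emptyset}a_f\,(1+\eta)^{u_f}\,\E\bigl[\psi_f(x')\mid\text{the pairs fixed so far}\bigr].
\]
Here $u_f$ counts the bits of $f$ in $U$ whose pairs are not yet fixed. Let $Z_0$ be the initial value of $Z$. We have $(1+\eta)^m\le e^{1/\Lambda}$ and $e^{2/\Lambda}\le 2$. Lemma~\ref{lem:drift} and~\eqref{eq:weight} thus give
\begin{equation}\label{eq:start}
\sum_y\pi_y+Z_0\le
\begin{cases}
12m^3 & \text{if $c$ is full,}\\
e^{2/\Lambda}\,\Phi(\cC,x)+12m^3 & \text{otherwise.}
\end{cases}
\end{equation}

Suppose we now fix the pair of $y$. Let $A$ and $A'$ be the total contribution to $Z$ of the patterns containing $y$, before and after doing so. If $A'>1$, we then add $y$ to $X$. Altogether $Z$ changes by $\min\{A',1\}-A$. For a random pair we have $\E[A']=A/(1+\eta)$. By convexity and $e^\eta-1\le\eta(1+\eta)$,
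\[
\E\bigl[e^{\eta\min\{A',1\}}\bigr]\le 1+(e^\eta-1)\,\E[A']\le e^{\eta A}.
\]
So $e^{\eta(Z-Z_0)}$ does not increase in expectation.

We choose the pair that minimizes the sum of $e^{\eta(Z-Z_0)}$ over all tests, up to an additive error of $1/n$. This sum starts at $q$ and ends at most $q+1\le 2Q$. At the end, every test therefore has $Z\le Z_0+m\Lambda\ln(2Q)$. Using the vector $\pi+\mathbf 1_X$ in the definition of the score gives $\Phi(\cC,x')\le\sum_y\pi_y+Z$. Together with~\eqref{eq:start}, this is the required bound.

To process $y$, we try $2(N+1)=M^{O(1)}$ pairs and inspect only the tests containing $y$. Each test has at most $Mm$ bits. The potential depends only on the number of false literals, which is a sum of independent indicators, so its conditional expectation is computed exactly in time $M^{O(1)}$. The exponentials are needed only to $O(\log(nM))$ bits of precision.
\end{proof}

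\subsection{Concluding the Proof of Theorem~\ref{thm:tool}}

Time is divided into steps $t=1,2,\dots$, and each update takes eight steps. The set of constraints changes in the first of them, and the output is reported after the last.

There is an \textbf{overlay} $O=(j,\tau)$ for each level $j\in\{0,\dots,L\}$ and each positive multiple $\tau$ of $2^j$. It is \textbf{active} at time $t$ if
\[
5\cdot 2^j<t-\tau<8\cdot 2^j .
\]
At most $\Lambda$ overlays are active at once. We write $(j',\tau')\prec(j,\tau)$ if $j'>j$, or if $j'=j$ and $\tau'<\tau$.

\begin{observation}\label{obs:order}
If $(j',\tau')\prec(j,\tau)$ are both active at some time $t$, then $\tau'+2^{j'}\le\tau$.
\end{observation}

\begin{proof}
This is immediate for $j'=j$. For $j'>j$, we have $\tau'+2^{j'}<t-4\cdot 2^{j'}\le t-8\cdot 2^j<\tau$.
\end{proof}

The following objects are determined by the constraints present at time $\tau$.
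\begin{itemize}
\item The \textbf{core} of $O$ consists of the bits of those constraints that were inserted after time $\tau-8\cdot 2^j$. For $j=L$ it consists of all $n$ bits instead.
\item Join two bits if they lie in a common pattern, and let $\dist(y)$ be the distance from $y$ to the core. The \textbf{quota} of $y$ is $N_y=\lfloor N(1+1/m)^{-\dist(y)}\rfloor$. The \textbf{support} $U$ is the set of bits with positive quota.
\item The \textbf{list} of $O$ consists of all pairs $(y,i)$ with $i\in[N_y]$, sorted by $i/N_y$.
\end{itemize}
At time $t$ the overlay uses a prefix of its list. The length of this prefix, rounded down, depends on $(t-\tau)/2^j$ as follows. It grows linearly from zero to the whole list on $[5,6]$, remains the whole list on $[6,7]$, and shrinks linearly to zero on $[7,8]$. Let $c^O_y(t)$ be the number of pairs of $y$ in the prefix.

\begin{observation}\label{obs:balanced}
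The vector $c^O(t)$ is balanced for every constraint present at time $\tau$.
\end{observation}

\begin{proof}
Let $a\in[0,1]$ be the last key in the prefix, or $0$ if the prefix is empty. Every bit has $aN_y-1\le c^O_y(t)\le aN_y$. If $y$ and $y'$ lie in a common pattern, then $N_y\le(1+1/m)(N_{y'}+1)$. Hence $c^O_y(t)\le(1+1/m)(c^O_{y'}(t)+2)$, which implies~\eqref{eq:balanced}.
\end{proof}

\begin{Algorithm}\label{alg:tool}
The algorithm of Theorem~\ref{thm:tool}.
\begin{enumerate}
\item \textbf{Output.} The assignment $x(t)$ is obtained from $0^n$ by applying the plans of the active overlays in the order $\prec$, each overlay $O$ with counts $c^O(t)$. Let $x^{O}(t)$ be the intermediate assignment just before $O$ is applied.
\item \textbf{Planning.} During steps $\tau+1,\dots,\tau+2^j$, compute the plan of $O=(j,\tau)$ on its support $U$ by Lemma~\ref{lem:plan}. Use the tests $(\cC,x^O(t),c^O(t))$, for every constraint $\cC$ present at time $\tau$ that has a bit in $U$, and every time $t$ at which $O$ is active.
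\end{enumerate}
\end{Algorithm}

By Observation~\ref{obs:order}, the plans that determine $x^O(t)$ are complete before the planning of $O$ begins. The tests are valid by Observation~\ref{obs:balanced}, and there are at most $nM\cdot 3\cdot 2^L\le Q$ of them.

\begin{proof}[Proof of Theorem~\ref{thm:tool}]
\textbf{Correctness.} Suppose the output is reported at time $t$. Let $\cC$ be a present constraint, inserted at time $t_0\le t-7$. Take the largest $j\le L$ with $7\cdot 2^j\le t-t_0$, and the multiple $\tau$ of $2^j$ with $6\cdot 2^j\le t-\tau<7\cdot 2^j$. Then $t_0<\tau<t$. If $j<L$, then $t-t_0<14\cdot 2^j$ and so $\tau-t_0<8\cdot 2^j$. In all cases, the bits of $\cC$ lie in the core of $O=(j,\tau)$. This overlay uses its whole list at time $t$, so $c^O(t)$ is full for $\cC$. The score of $\cC$ just after applying $O$ is therefore at most $\sigma$.

By Observation~\ref{obs:order}, every overlay $(j',\tau')$ applied after $O$ has $\tau<\tau'<t$, so $\cC$ was present at time $\tau'$. Either its support misses $\cC$, or the relevant test was included in its planning. In both cases it takes a score of $\phi$ to at most $e^{2/\Lambda}\phi+\sigma$. Thus $\Phi(\cC,x(t))\le e^2\Lambda\sigma=O(m^3\log^3(nM))$, and Observation~\ref{obs:score} applies.

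\textbf{Update time.} A level-$j$ core has at most $8\cdot 2^jMm$ bits; for $j=L$ this holds as $n\le 2^L$. The graph on bits has degree at most $M^3$, and quotas vanish beyond distance $2m\ln N$. Hence
\[
|U|\le 2^j\cdot M^{O(m\log(m\log n))}.
\]
To access the constraints present at time $\tau$, we keep for each bit a search tree of the versions of its constraint list from the last $O(n)$ steps. The list of $O$ is then found by breadth-first search and sorting.

At most $M|U|$ constraints meet $U$. Only $O(\Lambda)$ overlays preceding $O$ are ever active together with $O$, and each overrides a given bit during one interval of time, which we store. So each coordinate of $x^O(t)$ changes $O(\Lambda)$ times, and each coordinate of $c^O(t)$ at most $2N$ times. A constraint thus yields $M^{O(1)}$ distinct tests, which can be listed in time $M^{O(1)}$. Planning $O$ takes time $|U|M^{O(1)}$, and we spread this evenly over its $2^j$ steps.

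Finally, an active prefix changes by at most $N|U|/2^j+1$ pairs in one step, and we recompute $x_y(t)$ only for the bits in these pairs. Summing over the $L+1$ levels and the eight steps of an update gives the stated bound.
\end{proof}

\section{A $2^{\poly(k,\log\log n)}$ Update Time Algorithm}\label{sec:lll}

\begin{theorem}[Formalizing Result~\ref{res:main}]\label{thm:main}
There is a deterministic algorithm that explicitly maintains a solution of any dynamic $(k,d,d^{-50})$-instance on $n$ variables with worst-case update time $2^{(k+\log\log n)^{O(1)}}$.
\end{theorem}

We may assume $d\le 2^k$, since otherwise every event has probability zero. Throughout this section,
\[
\lambda=k+\lceil\log\log n\rceil+\lambda_0,\qquad V=2^{\lambda^4},\qquad R=\lambda^{40},\qquad\ell=\lambda^9,
\]
where $\lambda_0$ is a sufficiently large absolute constant. An instance has \textbf{slow growth} if every ball of radius $R$ in its dependency graph has at most $V$ events.

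We apply the same partial assignment procedure twice. The first application leaves an instance of slow growth, and the second leaves small components.

\subsection{The \textsc{Freeze} Algorithm}

Let $\cI$ be a $(k,d,p)$-instance with $p\le d^{-20}$. Let $J$ be the power of two in $[2k^2,4k^2)$, and put $b=\lceil 9\log d\rceil$ and $\theta=d^9p$. A \textbf{seed} $z$ gives every variable a round in $[J]$ and a value in $\{0,1\}$, using $1+\log J$ bits per variable. An event is \textbf{crowded} if more than $b$ of its variables have the same round.

\begin{Algorithm}\label{alg:freeze}
$\Freeze(\cI,z)$. Initially no variable is fixed and no event is covered. For $i=1,\dots,J$:
\begin{enumerate}
\item Call an uncovered event \textbf{alarmed} if it is crowded, or if its probability conditioned on the fixed variables is at least $\theta$.
\item Choose a maximal independent set $C_i$ of the alarmed events. Its members become \textbf{centers}, and they and their neighbors become \textbf{covered}.
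\item Fix each variable of round $i$ that lies in no covered event to its value in $z$.
\end{enumerate}
\end{Algorithm}

A \textbf{run} is an execution with any choice of the sets $C_i$. Its centers form an independent set, since a center is uncovered when it is chosen. Its \textbf{residual instance} consists of the events that still have an unfixed variable, restricted to their unfixed variables. The dependency graph of the residual instance is a subgraph of that of $\cI$.

\begin{lemma}\label{lem:residual}
The residual instance is a $(k,d,d^{19}p)$-instance. Any solution of it, together with the fixed variables, solves $\cI$. Every residual event is within distance $2$ of a center in $\cI$.
\end{lemma}

\begin{proof}
Suppose a variable of an event $A$ is fixed in round $i$. Then $A$ is uncovered after $C_i$ is chosen, so by maximality it was not alarmed. Its probability was thus below $\theta$, and at most $b$ of its variables are fixed in this round. It follows that every event ends with probability at most $2^b\theta\le d^{19}p<1$. In particular, an event with no unfixed variable does not occur. The last claim holds because every unfixed variable lies in a covered event.
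\end{proof}

We next define small certificates for a large cluster of centers. For an independent set $T$ of events, the \textbf{$T$-run} is the variant of $\Freeze(\cI,z)$ in which only members of $T$ can be alarmed. It involves no choices. A \textbf{candidate of order $s$} is an independent, $5$-linked set $T$ with $s\le|T|\le ks$. It is a \textbf{witness} for $z$ if the $T$-run makes every member of $T$ a center. For a given instance, this depends only on the seed bits of the variables of $T$.

\begin{lemma}\label{lem:prob}
Let $s\ge 2$ and let $z$ be uniformly random. For every event $A$, the expected number of witnesses of order $s$ that contain $A$ is at most $2^{-s}$.
\end{lemma}

\begin{proof}
Fix a candidate $T$. Its members are crowded independently, each with probability at most
\[
\binom{k}{b+1}J^{-b}\le(k^2/J)^b\le 2^{-b}\le d^{-9}.
\]
Condition on the rounds of all variables, and let $T'$ be the set of members that are not crowded. In the $T$-run, the set of variables fixed in a round is determined by the earlier rounds. As the events of $T'$ share no variables, the product of their conditional probabilities is a martingale. It starts at most at $p^{|T'|}$. The probability of a center never changes again, so the product ends at least at $\theta^{|T'|}$ if $T$ is a witness. By Markov's inequality, this has probability at most $d^{-9|T'|}$.

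Averaging over the rounds, $T$ is a witness with probability at most $(2d^{-9})^{|T|}$. By Proposition~\ref{prop:count}, the expectation in the lemma is at most
\[
\sum_{i\ge s}(ed^5)^i(2d^{-9})^i\le\sum_{i\ge s}(e/8)^i\le 2^{-s}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:witness}
Let $Y$ be a $5$-linked set of at least $s$ centers in a run of $\Freeze(\cI,z)$. Then there is a witness of order $s$ for $z$, all of whose members are within distance $2J$ of $Y$.
\end{lemma}

\begin{proof}
Let $A\in C_i$, and let $y$ be an unfixed variable of $A$ with round $i'<i$. Some center in $C_1\cup\dots\cup C_{i'}$ covers an event containing $y$. Choose one such center for each $y$, and call it a \emph{parent} of $A$. Thus $A$ has at most $k$ parents, each from an earlier round and within distance $2$. Let $P(A)$ consist of $A$ and all its ancestors. This set is $2$-linked and lies within distance $2J$ of $A$.

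We claim that if a set $T$ of centers is closed under taking parents, then the $T$-run chooses exactly $T\cap C_i$ in round $i$. Assume this for the rounds before $i$, and let $A\in T\cap C_j$ with $j\ge i$. Consider a variable of $A$ with round less than $i$. If the given run fixed it, then so did the $T$-run, which had a subset of the centers. If the given run did not fix it, then neither did the $T$-run, because the corresponding parent is in $T$. So $A$ has the same conditional probability in both runs at the start of round $i$, and it is uncovered in both. In the given run, $A$ is alarmed if $j=i$. It is not alarmed if $j>i$, since it would otherwise be covered in round $i$. The same therefore holds in the $T$-run, which proves the claim.

It remains to find a closed, $5$-linked set of the right size. Suppose first that $|P(A)|\ge s$ for some $A\in Y$. Among the $B\in P(A)$ with $|P(B)|\ge s$, take one from the earliest round. Then $|P(B)|\le 1+k(s-1)\le ks$, so $P(B)$ is a witness. Otherwise, order $Y$ so that every prefix is $5$-linked, and take the union of the sets $P(A)$ in this order until it first has at least $s$ members. This union is closed and $5$-linked, and has fewer than $2s\le ks$ members.
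\end{proof}

\begin{lemma}\label{lem:maintain}
After a batch of $u$ event insertions, event deletions, and changes of seed bits, a run and its residual instance can be updated deterministically in time $u\cdot 2^{\poly(\lambda)}$.
\end{lemma}

\begin{proof}
For each event and round we store a \emph{state}: whether the event is crowded, whether it is covered, and its fixed variables with their values. Let $W_1$ contain the inserted events, the former neighbors of deleted events, and the events with a variable whose seed changed. Let $W_{i+1}$ be the set of events within distance $3$ of $W_i$. We repair the rounds in order, ensuring that events outside $W_i$ keep their old state at the start of round $i$.

In round $i$, keep the surviving members of $C_i\setminus W_i$, and extend this set greedily by alarmed events within distance $1$ of $W_i$. Any other alarmed event was also alarmed in the old run, and the center that covered it has been kept. The new set is therefore maximal. Being covered changes only within distance $2$ of $W_i$, so states change only within $W_{i+1}$. Finally, $|W_{J+1}|\le u\,d^{3J+1}=u\cdot 2^{O(k^3)}$, and each state is computed in time $2^{O(\lambda)}$.
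\end{proof}

\subsection{Reducing to Slow Growth}

\begin{lemma}\label{lem:growth}
For a dynamic $(k,d,d^{-50})$-instance $\cI$, one can deterministically maintain a seed $z$ such that every run of $\Freeze(\cI,z)$ has a residual instance of slow growth. The worst-case update time is $2^{\poly(\lambda)}$.
\end{lemma}

\begin{proof}
Let $R'=R+2+2J$ and $s=\lceil R'\log d\rceil$. For each event $A$, define a constraint $\cC_A$ on the seed bits as follows. Consider each candidate $T$ of order $s$ in the ball of radius $R'$ around $A$. For each setting of the seed bits of its variables that makes $T$ a witness, include the pattern describing this setting. By Lemma~\ref{lem:prob},
\[
\sum_{f\in\cC_A}2^{-|f|}\le d^{R'}2^{-s}\le 1 .
\]
Patterns have at most $m=k^2s(1+\log J)=\poly(\lambda)$ literals. By Proposition~\ref{prop:count}, each $\cC_A$ has $2^{\poly(\lambda)}$ patterns, and it can be listed within this time. A seed bit occurs in at most $d^{R'+1}$ constraints.

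We maintain $z$ by Theorem~\ref{thm:tool} with $M=2^{\poly(\lambda)}$, which gives $K=2^{O(\lambda)}$. An update affects $\cC_A$ only if $A$ is within distance $R'+5$ of the updated event. We delete the old versions of these constraints and then insert the new ones. This takes worst-case time $2^{\poly(\lambda)}$.

Now fix a run and a residual event $A$. Take a maximal set of pairwise disjoint satisfied patterns of $\cC_A$, and let $X$ be the set of variables whose seed bits they use. Then $|X|\le mK$, and every witness of order $s$ within distance $R'$ of $A$ has a variable in $X$. \emph{Mark} every event within distance $2J$ of an event that has a variable in $X$. At most $\mu=mKd^{2J+1}$ events are marked.

Let $B$ be the ball of radius $R$ around $A$ in the residual instance. Using Lemma~\ref{lem:residual}, choose a center within distance $2$ of each event of $B$, and let $Y$ be the set of chosen centers. As $B$ is connected, $Y$ is $5$-linked in $\cI$. It lies within distance $R+2$ of $A$, and $|B|\le d^2|Y|$.

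Split the unmarked centers of $Y$ into maximal $5$-linked pieces. If a piece had at least $s$ centers, Lemma~\ref{lem:witness} would give a witness within distance $2J$ of the piece. This witness would have a variable in $X$, so a center of the piece would be marked. Hence every piece has fewer than $s$ centers. Unless it is all of $Y$, a piece is within distance $5$ of a marked center. Therefore
\[
|B|\le d^2\bigl(s+\mu+\mu d^5s\bigr)=2^{O(\lambda^3)}\le V.\qedhere
\]
\end{proof}

\subsection{Shattering Instances of Slow Growth}

We give each event an identifier in $[nd]$ when it is inserted, consisting of its first variable and an index in $[d]$ that is free at that variable. Residual events inherit these identifiers.

\begin{lemma}\label{lem:local}
There is a deterministic rule that maps every $(k,d,d^{-31})$-instance of slow growth to a seed with no witness of order $\ell$. The seed bits of a variable depend only on the events within distance $\poly(\lambda)$ of the events containing it, and can be computed in time $2^{\poly(\lambda)}$.
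\end{lemma}

\begin{proof}
Let $r=5k\ell+1$, and let $H$ be the graph that joins events at distance at most $2r$. Consider Proposition~\ref{prop:nd} with $S=V^3$. Let $D$ be its bound on distances, and let $t$ be its number of rounds plus $D+2$. Then $t=O(\lambda^{28})$ and $r=O(\lambda^{10})$, so $4tr\le R$. By slow growth, every ball of radius $2t$ in $H$ has at most $V$ events.

\textbf{The decomposition.} Apply Proposition~\ref{prop:linial} to the $2t$-th power of $H$. It gives labels in $[V^3]$ that differ on any two events within $H$-distance $2t$. Run the algorithm of Proposition~\ref{prop:nd} on $H$ with these labels as identifiers.

Its guarantee still holds, although labels may repeat. For any event $A$, the subgraph of $H$ induced by the ball of radius $t$ around $A$ has distinct labels, so the algorithm is correct on it. The events within distance $D+1$ of $A$ have the same outputs in this subgraph and in $H$. Hence the monochromatic component of $A$ in $H$ lies within distance $D$ of $A$. We obtain $O(\log V)$ colors, and we call the monochromatic components \emph{clusters}.

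\textbf{The seed.} Let each variable be owned by the event of least identifier that contains it. Let $Z_A$ be the number of witnesses of order $\ell$ that contain $A$. For a uniform seed, $\E[Z_A]\le 2^{-\ell}$ by Lemma~\ref{lem:prob}. The value $Z_A$ depends only on variables whose owners are within distance $r$ of $A$. These owners are pairwise adjacent in $H$, so they meet at most one cluster of each color.

Process the colors in order. Each cluster of the current color fixes the seed bits of the variables it owns, one at a time. It does so without increasing the conditional expectation of $\sum_AZ_A$, where the sum is over the events within distance $r$ of the cluster. This sum has at most $V$ terms, and different clusters of one color affect different terms. Each color therefore multiplies the largest conditional expectation of any $Z_A$ by at most $V$. At the end,
\[
Z_A\le 2^{-\ell}\,V^{O(\log V)}=2^{-\lambda^9+O(\lambda^8)}<1
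\]
for every $A$, so there is no witness.

The whole procedure takes $\poly(\lambda)$ rounds in the dependency graph, and each conditional expectation is computed by enumeration in time $2^{\poly(\lambda)}$. The seed of one variable is thus obtained by simulating the procedure on a ball with $d^{\poly(\lambda)}=2^{\poly(\lambda)}$ events.
\end{proof}

\subsection{Concluding the Proof of Theorem~\ref{thm:main}}

\begin{Algorithm}\label{alg:main}
After an update to the instance $\cI$:
\begin{enumerate}
\item Update the seed $z$ of Lemma~\ref{lem:growth}.
\item Update a run of $\Freeze(\cI,z)$ with $p=d^{-50}$, and its residual instance $\cI_1$, by Lemma~\ref{lem:maintain}.
\item Let $z_1$ be the seed that Lemma~\ref{lem:local} assigns to $\cI_1$. Recompute it within distance $\poly(\lambda)$ of the changes to $\cI_1$.
\item Update a run of $\Freeze(\cI_1,z_1)$ with $p=d^{-31}$, and its residual instance $\cI_2$, by Lemma~\ref{lem:maintain}.
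\item Solve every component of $\cI_2$ that changed, by Proposition~\ref{prop:static}.
\end{enumerate}
Each variable takes its value from the run that fixes it, or otherwise from the solution of $\cI_2$.
\end{Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:residual} and~\ref{lem:growth}, $\cI_1$ is a $(k,d,d^{-31})$-instance of slow growth. So $z_1$ has no witness of order $\ell$. By Lemma~\ref{lem:witness}, every $5$-linked set of centers in the second run has fewer than $\ell$ members. Choosing a center within distance $2$ of each event in a component of $\cI_2$ gives a $5$-linked set. Every component of $\cI_2$ therefore has fewer than $\ell d^2$ events.

By Lemma~\ref{lem:residual}, $\cI_2$ is a $(k,d,d^{-12})$-instance, so Proposition~\ref{prop:static} solves each component in time $2^{\poly(\lambda)}$. Applying Lemma~\ref{lem:residual} twice shows that the combined assignment solves $\cI$.

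Step 1 takes worst-case time $2^{\poly(\lambda)}$. Each of the other four steps takes time $2^{\poly(\lambda)}$ per change made by the preceding steps, where an altered event counts as a deletion and an insertion. The total is $2^{\poly(\lambda)}$ for every update.
\end{proof}

\section{Locally Checkable Problems}

A \textbf{locally checkable labeling} problem~\cite{NS95} on graphs of constant maximum degree $\Delta$ asks for vertex labels from a finite set, such that the ball of a fixed radius $r$ around each vertex passes a given check. In a randomized LOCAL algorithm, the vertices know $n$ and use a number of private random bits bounded in terms of $n$, from which they may draw identifiers. The algorithm must succeed with probability at least $1-1/n$.

\begin{theorem}[Formalizing Result~\ref{res:lcl}]\label{thm:lcl}
Let $\mathcal G$ be a class of graphs of maximum degree at most a constant $\Delta$, closed under taking induced subgraphs and adding isolated vertices. Suppose a locally checkable labeling problem has a randomized LOCAL algorithm on $\mathcal G$ with $T(n)=o(\log n)$ rounds. Then a valid labeling of an $n$-vertex graph that stays in $\mathcal G$ can be maintained deterministically under edge insertions and deletions, with worst-case update time $2^{(\log\log n)^{O(1)}}$.
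\end{theorem}

\begin{proof}
We use the reduction of Chang and Pettie~\cite{CP19}. For a constant $n_0$, let $t=T(n_0)+r+1$ and $d=(\Delta+1)^{2t}$. Since $T(n)=o(\log n)$, we can choose $n_0$ with $d^{50}\le n_0$.

Run the algorithm on the current graph while telling the vertices that there are $n_0$ of them. The variables are their $O(n)$ random bits, and $A_v$ is the event that the check at $v$ fails. The ball of radius $t$ around $v$ has at most $n_0$ vertices. Padding it with isolated vertices gives an $n_0$-vertex graph in $\mathcal G$ on which the check at $v$ behaves identically. Hence $\Pr(A_v)\le 1/n_0\le d^{-50}$. Each $A_v$ has $O(1)$ variables and shares variables with at most $d$ events, counting itself.

An edge update changes $O(1)$ events. We delete their old versions and insert the new ones using Theorem~\ref{thm:main}. We then recompute the labels within distance $t$ of the updated edge and of each vertex whose bits changed.
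\end{proof}

Fix $\eps>0$ and a sufficiently large constant $\Delta$. In $(\log\log n)^{O(1)}$ randomized rounds, one can color triangle-free graphs with $(4+\eps)\Delta/\ln\Delta$ colors, and graphs of girth at least five with $(1+\eps)\Delta/\ln\Delta$ colors~\cite{PS15,DZ26}. Both classes satisfy the closure conditions of Theorem~\ref{thm:lcl}.

\begin{corollary}
For every $\eps>0$ and every sufficiently large constant $\Delta$, a $(4+\eps)\Delta/\ln\Delta$ coloring of a fully dynamic triangle-free graph of maximum degree at most $\Delta$ can be maintained deterministically with worst-case update time $2^{(\log\log n)^{O(1)}}$. For graphs of girth at least five, $(1+\eps)\Delta/\ln\Delta$ colors suffice.
\end{corollary}

\end{document}
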